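\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmi}{Theorem}
\newtheorem*{cori}{Corollary}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\title[Flexibility of subriemannian geodesics]{Flexibility of geodesics and the theorems of Serre and Lyusternik--Fet in subriemannian geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the existence of geodesics for subriemannian structures of high step, where singular curves obstruct the classical variational methods. Fix a rank $m\geq2$ and an integer $r\geq 2$. On any manifold of sufficiently large dimension, and for any contractible loop, we prove that the structures with a closed normal geodesic uniformly close to that loop contain an open and dense set in the $C^r$ topology. The same holds for paths with prescribed endpoints. This gives generic versions of the theorems of Lyusternik--Fet and of Serre in every rank, with arbitrarily high multiplicity and no assumption on the topology. In free Carnot groups of step at least $27$ no perturbation is needed: every horizontal curve is a limit of geodesics with the same endpoints. In particular, Carnot groups can contain closed geodesics.
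\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the existence of geodesics in the presence of a nonholonomic constraint. A \emph{subriemannian structure} of rank $m$ on a connected $n$-manifold $M$ is a smooth bracket generating distribution $\Delta$ of rank $m$, together with a smooth scalar product on it. Given a local orthonormal frame $X_1,\ldots,X_m$, the \emph{horizontal} curves are the solutions of
\[
\dot\gamma=\sum_{i=1}^m u_iX_i(\gamma),\qquad u\in L^2(I,\R^m),\quad I=[0,1],
\]
and their speed is $|u|$. A \emph{geodesic} is a nonconstant horizontal curve of constant speed which is locally length minimizing. It is \emph{closed} if it extends to a periodic geodesic. The structure is encoded by the Hamiltonian
\[
H(q,p)=\frac12\sum_{i=1}^m\langle p,X_i(q)\rangle^2
\]
on $T^*M$. Its orbits with $H>0$ project to geodesics \cite{ABB}, which are called \emph{normal}.

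Two classical theorems produce geodesics on a compact riemannian manifold. By Serre \cite{Serre} there are infinitely many between any two points, and by Lyusternik and Fet \cite{LF} there is a closed one. Boarotto and Lerario \cite{BL} showed that the horizontal path space has the topology needed to repeat the first proof, and obtained Serre's theorem at the regular values of the endpoint map. Lerario and Mondino \cite{LM} obtained the Lyusternik--Fet theorem for contact structures.

Beyond these cases the difficulty comes from the singular curves, that is, the critical points of the endpoint map. Regular values need not exist \cite{LRT}. For generic structures of rank at least three, singular curves can be bypassed in the two-point problem \cite{ABL}. That argument does not apply in rank two, nor to the free loop space, which contains the constant curves. We know of no published result that gives closed geodesics for generic structures of high step on a simply connected manifold.

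We show that in high step there is a second source of geodesics, which has nothing to do with topology. The starting point is a familiar picture.

\begin{example}
In the Heisenberg group, a unit speed geodesic with vertical momentum $1/\varepsilon$ is a helix of radius $\varepsilon$. It follows a curve transverse to the distribution, and the direction of this curve is dictated by the bracket $[X_1,X_2]$. Suppose instead that a large momentum annihilates all brackets up to some high order. Then the brackets have almost no effect on the motion at small scale. On the other hand, a perturbation of the distribution of size $\varepsilon$ changes the Hamiltonian by a quantity of order one. We will use such a perturbation to choose both the shape of the helix and its axis.
\end{example}

Let $\mathcal S_m(M)$ be the set of subriemannian structures of rank $m$ on $M$. We identify a structure with its Hamiltonian, a section of $\mathrm{Sym}^2TM$, and use the Whitney $C^r$ topology. Let $\nu(m,k)$ be the dimension of the free nilpotent Lie algebra of rank $m$ and step $k$. A closed normal geodesic is \emph{nondegenerate} if $1$ is not an eigenvalue of its linearized Poincar\'e map in the energy level. A normal geodesic between two points is nondegenerate if its endpoints are not conjugate. Uniform distances between curves refer to an auxiliary riemannian metric.

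\begin{thmi}[Generic flexibility of normal geodesics]
Let $m\geq 2$, $r\geq2$ and $\dim M\geq \nu(m,2r+1)+2$. Fix $\eta>0$ and a continuous curve $\Gamma:I\to M$ which is either a contractible loop or a path with distinct endpoints. Consider the structures that have a nondegenerate normal geodesic $\gamma:I\to M$ at uniform distance less than $\eta$ from $\Gamma$, closed in the first case and with the same endpoints as $\Gamma$ in the second. They form an open and dense subset of $\mathcal S_m(M)$ for the $C^r$ topology.
\end{thmi}

For instance, when $m=r=2$ the theorem applies from dimension $16$ on. The manifold need not be compact and can be $\R^n$.

\begin{cori}[Generic Lyusternik--Fet and Serre theorems]
With $m$, $r$ and $M$ as above, fix an integer $k$, a nonempty open set $U\subset M$ and two points $x\neq y$. On a $C^r$-open and dense subset of $\mathcal S_m(M)$ there are at least $k$ closed geodesics contained in $U$, and at least $k$ geodesics from $x$ to $y$, all with distinct images.
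\end{cori}

Nothing of this kind holds in riemannian geometry, where a small ball contains no closed geodesic and this persists under $C^1$-small perturbations.

The most symmetric structures are not reached by a genericity statement, and in fact Carnot groups have no closed normal geodesics \cite{LP}. Our second result shows that they can nevertheless be just as flexible, thanks to their abnormal geodesics.

\begin{thmi}[Flexibility in Carnot groups]
Let $\G$ be the free Carnot group of rank $m\geq2$ and step $k\geq 27$. Every nonconstant horizontal curve of constant speed in $\G$ is a $W^{1,2}$-limit of geodesics with the same endpoints. If the curve is a loop, the geodesics can be taken closed.
\end{thmi}

Thus the conclusions of both classical theorems hold in the contractible manifold $\G$. Any two points are joined by infinitely many geodesics, and by dilation there are closed geodesics of every length. To our knowledge these are the first closed geodesics found in a Carnot group.

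We should say what is not proved here. We do not decide whether the two classical theorems hold for \emph{every} compact subriemannian manifold. We also do not obtain density in the $C^\infty$ topology. Our perturbations are large on brackets of high order, and this is why the dimension has to grow with $r$.

\subsection{Related work}
Geodesics that spiral around a transverse curve were studied in the three-dimensional contact case by Colin de Verdi\`ere, Hillairet and Tr\'elat \cite{CHT}. There the curve is a Reeb orbit and cannot be prescribed. For generic riemannian metrics, Rademacher \cite{Rad} found infinitely many closed geodesics on closed simply connected manifolds, and Irie \cite{Irie} proved that on closed surfaces their union is dense. Our proof uses neither Morse theory nor recurrence. Its last step, which makes a given orbit nondegenerate, is in the spirit of Klingenberg and Takens \cite{KT}.

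The proof of minimality in the Carnot case follows the scheme of Montgomery \cite{Mon} and of Liu and Sussmann \cite{LS}. The idea of using a constraint $\int P^2dx$, where $\{P=0\}$ is a singular algebraic curve, comes from Chitour, Jean, Monti, Rifford, Sacchelli, Sigalotti and Socionovo \cite{CJM}. Geodesics in Carnot groups that branch or lose regularity at an interior point were constructed by Rossi, Schiavoni Piazza and Socionovo \cite{RSS}; see also \cite{CLN}. What we add is a geodesic arc that leaves one straight line and merges into another, and the use of such arcs to prove density.

\subsection{Structure of the paper}
Section \ref{sec:loops} recalls some facts on free Carnot groups and constructs the profile of our helices (Lemma \ref{lemma:loop}). Section \ref{sec:generic} contains the main construction, an invariant cylinder of geodesics around a given curve (Proposition \ref{prop:cylinder}), and the proof of generic flexibility (Theorem \ref{thm:generic}). Carnot groups are treated in Section \ref{sec:carnot}, which does not depend on Section \ref{sec:generic}. Two perturbation lemmas of a standard type are proved in the Appendix.

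\section{Loops in free Carnot groups}\label{sec:loops}
\subsection{Some preliminary results}
Let $\G_{m,k}$ be the free Carnot group of rank $m$ and step $k$, with identity $e$ and orthonormal left invariant generators $e_1,\ldots,e_m$. For a control $u$, let $g_u(t)$ be its trajectory from $e$, and let $F(u)=g_u(1)$ be the endpoint map. The projection of $g_u$ to the abelianization $\R^m$ is the curve $t\mapsto\int_0^tu$. We use the following standard facts; see \cite{ABB,Chen,Jean}.

\begin{itemize}
\item[(F1)] The point $F(u)$ determines, and is determined by, the iterated integrals of $u$ of order at most $k$. In particular, take a $1$-form on $\R^m$ with polynomial coefficients of degree less than $k$. Its integral along the projection of a horizontal curve depends only on the endpoints of that curve in $\G_{m,k}$.
\item[(F2)] Suppose that $u$ is bounded and $F(u)=e$. For any smooth vector fields $X_i$ on a manifold, the time-one flow of $\delta\sum u_iX_i$ is $\mathrm{Id}+O(\delta^{k+1})$, locally uniformly with all derivatives. This follows from (F1) and the Volterra expansion of the flow.
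\item[(F3)] (Chow--Rashevskii.) For suitable indices $i_1,\ldots,i_N$, the map
\[
\Phi(t)=\exp(t_1e_{i_1})\cdots\exp(t_Ne_{i_N})
\]
is a submersion on an open dense subset of $\R^N$. Moreover, points near $e$ are reached from $e$ by short concatenations of horizontal segments.
\item[(F4)] In the right trivialization, $d_uF(v)=\int_0^1\mathrm{Ad}_{g_u(t)}\big(\sum v_i(t)e_i\big)\,dt$.
\end{itemize}

A control is \emph{regular} if $d_uF$ is onto. If $u$ is regular and real analytic, then $d_uF$ is already onto on the smooth variations supported in any given open interval. Indeed, by (F4), a covector that annihilates the images of these variations annihilates the analytic curves $\mathrm{Ad}_{g_u(t)}e_i$ on that interval, hence on all of $I$.

\subsection{The model loop}
The Heisenberg group is $\G_{2,2}$. We identify it with $\R^3$ by exponential coordinates.

\begin{lemma}\label{lemma:loop}
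For every $k\geq2$ there is a smooth control $u:\R/\Z\to\R^2$ with $|u|\equiv1$, whose trajectory is closed in $\G_{2,k}$ and projects to an embedded circle in the Heisenberg group.
\end{lemma}
\begin{proof}
Let $\mathcal Z=F^{-1}(e)$, where $F$ is the endpoint map of $\G_{2,k}$. By (F3) there is a regular control. Following it by its reverse gives a regular point of $\mathcal Z$. We approximate this point by a trigonometric polynomial, and then restore the endpoint with the implicit function theorem, using finitely many trigonometric polynomials as directions. This gives a regular trigonometric polynomial $u_0\in\mathcal Z$.

Let $u\in\mathcal Z$ be any regular trigonometric polynomial. For $\tau\in\R/\Z$ and $0<\ell<1$, let $\Psi_{\tau,\ell}(u)\in\R^3$ be the endpoint in the Heisenberg group of the control $u|_{[\tau,\tau+\ell]}$. We claim that the differentials of the maps
\[
u\mapsto u(\tau)\in\R^2\qquad\text{and}\qquad u\mapsto\Psi_{\tau,\ell}(u)\in\R^3
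\]
are onto on the smooth elements of $\ker d_uF$. Any value is attained by a variation supported near $\tau$, respectively inside the arc $(\tau,\tau+\ell)$. The effect of this variation on $F$ can then be cancelled by a variation supported in a disjoint interval. This proves the claim. By density and compactness, trigonometric polynomials of bounded degree suffice as variations, as long as $(\tau,\ell)$ stays in a compact set.

Let $\mathcal T$ be the space of trigonometric polynomials of sufficiently high degree. Near $u_0$ the set $\mathcal Z\cap\mathcal T$ is a manifold, and $(u,\tau)\mapsto u(\tau)$ is a submersion there. The pairs with $u(\tau)=0$ have codimension two, so they project to a null subset of $\mathcal Z\cap\mathcal T$. We thus find a regular $u_1\in\mathcal Z\cap \mathcal T$ without zeros.

There is $\ell_0>0$ such that every $u$ uniformly close to $u_1$ has no zeros and has a plane curve $\int u$ that is injective on parameter intervals of length $\ell_0$. Now repeat the argument at $u_1$ with the map $(u,\tau,\ell)\mapsto\Psi_{\tau,\ell}(u)$, for $\ell\in[\ell_0,1-\ell_0]$. Its zeros have codimension three and $(\tau,\ell)$ has only two dimensions. Hence for some $u\in\mathcal Z$ near $u_1$ it has no zeros, and the Heisenberg trajectory of $u$ is embedded. It remains to dilate the loop to length one and to parametrize it by arc length.
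\end{proof}

\section{Geodesics along a prescribed curve}\label{sec:generic}
\subsection{The invariant cylinder}
We work in $S\times\R^{n-1}$ with its flat metric, and put $\Gamma(s)=(s,0)$. There are two cases. In the \emph{closed case} $S=\R/\Z$. In the \emph{open case} $S=\R$, and the parameter $s$ is restricted to $[-1,2]$. Covectors are written as rows, and $DX$ is the Jacobian matrix of $X$. For a frame $X_1,\ldots,X_m$, Hamilton's equations read
\be\label{eq:ham}
\dot q=\sum_i h_iX_i(q),\qquad \dot p=-\sum_i h_i\,p\,DX_i(q),\qquad h_i=\langle p,X_i(q)\rangle.
\ee

\begin{prop}\label{prop:cylinder}
Let $X_1,\ldots,X_m$ be smooth, pointwise independent vector fields near $\Gamma$, and let $K=2r+1$. Assume that:
\begin{itemize}
\item[(a)] the vectors $X_1$, $X_2$, $[X_1,X_2]$ and $\dot\Gamma$ are independent along $\Gamma$;
\item[(b)] there is a smooth, nowhere zero covector field $\lambda(s)$ along $\Gamma$ that annihilates the $X_i$ and all their brackets of length at most $K$.
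\end{itemize}
Then, for arbitrarily small $\delta>0$, there are smooth vector fields $Y_i$ supported in an $O(\delta)$-neighborhood of $\Gamma$, with $\|Y_i\|_{C^r}=O(\delta)$, such that the frame $X_i+Y_i$ has an embedded normal geodesic on $I$ at uniform distance $O(\delta)$ from $\Gamma|_I$. This geodesic is closed in the closed case, and joins $\Gamma(0)$ to $\Gamma(1)$ in the open case.
\end{prop}

\begin{proof}
Put $\varepsilon=\delta^K$. Take the control $u$ of Lemma \ref{lemma:loop} with $k=K+1$, and set $u_i=0$ for $i>2$. In this proof, for a function $f$ of $(s,\tau)$, the notation $f=O(b)$ means that $f$ \emph{and each of its derivatives} in $(s,\tau)$ are bounded by a constant times $b$, uniformly for small $\delta$.

\smallskip
\emph{Step 1: a cylinder of small loops.} Define $(\gamma_0,\lambda_0)(s,\tau)$, for $|\tau|\leq2$, by
\be\label{eq:transport}
\partial_\tau\gamma_0=\delta\sum u_i(\tau)X_i(\gamma_0),\qquad \partial_\tau\lambda_0=-\delta\sum u_i(\tau)\lambda_0DX_i(\gamma_0),
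\ee
with initial value $(\Gamma(s),\lambda(s))$ at $\tau=0$. This is the cotangent lift of a flow that does not depend on $s$. Therefore
\be\label{eq:pairing}
\langle\lambda_0,\partial_s\gamma_0\rangle=a(s),\qquad\text{where } a(s)=\langle\lambda(s),\dot\Gamma(s)\rangle.
\ee
For every vector field $Z$ we have $\partial_\tau\langle\lambda_0,Z\rangle=\delta\sum u_i\langle\lambda_0,[X_i,Z]\rangle$. By (b) and downward induction on $j$, a bracket $Z$ of length $j\leq K+1$ satisfies $\langle\lambda_0,Z\rangle=O(\delta^{K+1-j})$. In particular
\be\label{eq:deep}
\langle\lambda_0,X_i(\gamma_0)\rangle=O(\varepsilon).
\ee

By (F2), applied to the lifted vector fields, the values of $(\gamma_0,\lambda_0)$ at $(s,\tau)$ and at $(s,\tau-1)$ differ by $O(\delta^2\varepsilon)$ for $\tau\in I$. Fix a smooth function $\chi$ on $I$, equal to $0$ near $0$ and to $1$ near $1$, and set
\[
(\gamma,\lambda_1)(s,\tau)=(1-\chi(\tau))\,(\gamma_0,\lambda_0)(s,\tau)+\chi(\tau)\,(\gamma_0,\lambda_0)(s,\tau-1).
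\]
This map extends smoothly with period one in $\tau$, and $\gamma(s,0)=\Gamma(s)$. It satisfies \eqref{eq:transport}, \eqref{eq:pairing} and \eqref{eq:deep} up to errors $O(\delta^2\varepsilon)$.

\smallskip
\emph{Step 2: the cylinder is embedded.} Let $(c(\tau),A(\tau))\in\R^2\times\R$ be the Heisenberg trajectory of $u$. By (a), the map
\[
E(s,w)=\exp\big(w_1X_1+w_2X_2+w_3[X_1,X_2]\big)(\Gamma(s))
\]
is a bi-Lipschitz embedding for small $w\in\R^3$. The second order expansion of the flow gives
\[
\gamma(s,\tau)=E\big(s,\delta c(\tau),\delta^2A(\tau)\big)+O(\delta^3).
\]
Recall that $|\dot c|=1$ and that $(c,A)$ is an embedding of $\R/\Z$. Hence there are constants $c_0,\ell_0>0$ such that, for small $\delta$,
\[
|\gamma(s,\tau)-\gamma(s',\tau')|\geq
\begin{cases}c_0\big(|s-s'|+\delta|\tau-\tau'|\big)&\text{if }|\tau-\tau'|\leq\ell_0,\\ c_0\delta^2&\text{otherwise.}\end{cases}
\]
Moreover the vectors
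\be\label{eq:tangent}
\partial_s\gamma=\dot\Gamma+O(\delta),\qquad \delta^{-1}\partial_\tau\gamma=\sum u_iX_i(\Gamma)+O(\delta)
\ee
are uniformly independent, and the derivatives of order $j$ of $\gamma$ in the variables $(s,\delta\tau)$ are bounded by a constant times $\delta^{1-j}$.

So the image $\Sigma$ of $\gamma$ is an embedded surface. In a ball centered on $\Sigma$, of radius a small multiple of $\delta^2$, it consists of a single sheet. After magnification by $\delta^{-2}$, this sheet is $C^\infty$-close to a plane. It follows that the nearest point projection is smooth on the tube of radius $c_1\delta^2$ around $\Sigma$, for some $c_1>0$. (In the open case we stay away from the boundary of $\Sigma$.) Let $\pi(q)=(s,\tau)$ be the parameters of the point nearest to $q$. The magnified picture gives the following bounds on the tube, up to constants:
\be\label{eq:tube}
|D^j(f\circ\pi)|\lesssim b\,\delta^{-2j}\quad\text{if } f=O(b),\qquad\quad |D^j(q-\gamma(\pi(q)))|\lesssim\delta^{2-2j}.
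\ee
At the points of $\Sigma$, the differential $D\pi$ is the orthogonal projection onto $T\Sigma$ followed by $(d\gamma)^{-1}$. By \eqref{eq:tangent}, as a function of $(s,\tau)$ it is $O(1/\delta)$.

\smallskip
\emph{Step 3: the momentum.} By Step 1,
\[
\langle\lambda_1,\partial_s\gamma\rangle=a+O(\delta^2\varepsilon),\qquad \langle\lambda_1,\delta^{-1}\partial_\tau\gamma\rangle=O(\varepsilon).
\]
In view of \eqref{eq:tangent}, there is a covector $\mu(s,\tau)=O(1)$ such that $p=\lambda_1/\varepsilon+\mu$ satisfies
\[
\beta:=\langle p,d\gamma\rangle=\frac{a(s)}{\varepsilon}\,ds+\delta\,d\tau .
\]
We take for $\mu$ the solution of least norm of these two linear equations. The form $\beta$ is closed. The vector field
\[
V=\frac{1-\varepsilon a(s)}{\delta}\,\partial_\tau+\varepsilon^2\,\partial_s
\]
satisfies $\beta(V)=1$. Our goal is to perturb the frame so that $(\gamma,p)$ maps the integral curves of $V$ to solutions of \eqref{eq:ham}, with $h_i=u_i$.

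\smallskip
\emph{Step 4: the values of the perturbation.} Define
\[
\xi=V\gamma-\sum u_iX_i(\gamma),\qquad b_i=u_i-\langle p,X_i(\gamma)\rangle,\qquad W=\frac{p^{\,T}}{|p|^{2}}.
\]
By Step 1 we have $\xi=O(\varepsilon)$ and $b_i=O(1)$. Since $\lambda$ has no zeros, $W=O(\varepsilon)$. From $\beta(V)=1$ and $|u|=1$ we get $\langle p,\xi\rangle=\sum u_ib_i$. Hence the vectors
\[
y_i=u_i\xi+\big(b_i-u_i\langle p,\xi\rangle\big)W=O(\varepsilon)
\]
satisfy $\sum u_iy_i=\xi$ and $\langle p,y_i\rangle=b_i$. In other words, for the fields $\tilde X_i=X_i+y_i\circ\pi$ we have
\be\label{eq:values}
V\gamma=\sum u_i\tilde X_i(\gamma),\qquad \langle p,\tilde X_i(\gamma)\rangle=u_i.
\ee

\smallskip
\emph{Step 5: the normal derivatives of the perturbation.} The error in the second Hamilton equation is the covector
\[
C=Vp+\sum u_i\,p\,D\tilde X_i(\gamma).
\]
We first check that $C=O(1/\delta)$. By Step 1, the leading terms cancel:
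\[
\frac1\varepsilon\Big(\delta^{-1}\partial_\tau\lambda_1+\sum u_i\lambda_1DX_i(\gamma)\Big)=O(\delta).
\]
The other terms coming from $V\lambda_1/\varepsilon$ are $O(1)$. Those containing $\mu$ are $O(1/\delta)$. Finally $p\,D(y_i\circ\pi)=O(1/\delta)$, by the last sentence of Step 2.

Next we check that $C$ annihilates $T\Sigma$. Let $Z$ be $\partial_s$ or $\partial_\tau$. Differentiate the second identity in \eqref{eq:values} along $Z$, multiply by $u_i$ and sum. Since $|u|=1$, this gives
\[
\langle Zp,V\gamma\rangle+\sum u_i\langle p,D\tilde X_i(\gamma)\,Z\gamma\rangle=0.
\]
On the other hand, $0=d\beta(V,Z)=\langle Vp,Z\gamma\rangle-\langle Zp,V\gamma\rangle$. Adding the two identities we obtain $\langle C,Z\gamma\rangle=0$.

Let $\rho$ be a cutoff function supported in the tube, equal to $1$ near $\Sigma$, with $|D^j\rho|\lesssim\delta^{-2j}$. In the open case, we require $\rho=1$ only near the part $s\in I$ of $\Sigma$, and we let $\rho$ vanish for $s\notin(-\frac12,\frac32)$. Define
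\[
Y_i(q)=\rho(q)\Big(y_i-u_i\,\langle C,q-\gamma\rangle\,W\Big),
\]
where $y_i$, $u_i$, $C$, $\gamma$ and $W$ are evaluated at $\pi(q)$. By \eqref{eq:tube},
\[
\|Y_i\|_{C^r}\lesssim\varepsilon\,\delta^{-2r}=\delta.
\]
On $\Sigma$, for $s\in I$, we have $X_i+Y_i=\tilde X_i$. Because $C$ annihilates $T\Sigma$, we also have there
\[
D(X_i+Y_i)=D\tilde X_i-u_i\,W\otimes C .
\]
Since $\langle p,W\rangle=1$, it follows that
\[
\sum u_i\,p\,D(X_i+Y_i)=\sum u_i\,p\,D\tilde X_i-C=-Vp.
\]
Together with \eqref{eq:values}, this says that $(\gamma,p)$ maps the integral curves of $V$ to solutions of \eqref{eq:ham} for the frame $X_i+Y_i$, on the level $H=\frac12$.

\smallskip
\emph{Step 6: the geodesic.} Along the integral curve of $V$ that starts at $(0,0)$ we have $s=\varepsilon^2t$. When $s=1$, the lift of $\tau$ to $\R$ equals
\[
\frac{1}{\delta\varepsilon^{2}}\Big(1-\varepsilon\int_0^1a(s)\,ds\Big).
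\]
This quantity is continuous in $\delta$ and tends to infinity as $\delta\to0$. So it is an integer for arbitrarily small values of $\delta$. For these values the geodesic ends at $\gamma(1,0)=\Gamma(1)$, and in the closed case the Hamiltonian orbit is periodic. The geodesic is embedded, because $\gamma$ is an embedding and $s$ is increasing. Finally, $s\in I$ is a constant speed parameter, and $|\gamma(s,\tau)-\Gamma(s)|\lesssim\delta$.
\end{proof}

\subsection{Generic flexibility and its consequences}

\begin{thm}\label{thm:generic}
Let $m\geq2$, $r\geq2$ and $n=\dim M\geq\nu(m,2r+1)+2$. Let $\Gamma:I\to M$ be a contractible loop or a path with distinct endpoints, and let $\eta>0$. The set of structures having a nondegenerate normal geodesic at uniform distance less than $\eta$ from $\Gamma$, respectively closed or with the same endpoints as $\Gamma$, is open and dense in $\mathcal S_m(M)$ for the $C^r$ topology.
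\end{thm}
\begin{proof}
A $C^2$-small change of $H$ is a $C^1$-small change of its Hamiltonian vector field on compact sets. Openness therefore follows from nondegeneracy and the implicit function theorem.

To prove density, fix a structure in $\mathcal S_m(M)$. Since $n\geq3$, we may assume that $\Gamma$ is smooth and embedded, at the price of a smaller $\eta$. In the case of a path, we extend $\Gamma$ to an embedding of $\R$. The bundles $TM$ and $\Delta$ are trivial along $\Gamma$. Thus $\Gamma$ has a neighborhood $S\times\R^{n-1}$, as in Proposition \ref{prop:cylinder}, on which $\Delta$ has an orthonormal frame $X_1,\ldots,X_m$. All the perturbations below are compactly supported in this neighborhood.

We first obtain condition (a) by a $C^\infty$-small perturbation. By transversality we can make $X_1$, $X_2$ and $\dot\Gamma$ independent along $\Gamma$. Choose a function $f$ with $f=0$ and $X_1f=1$ on $\Gamma$. Adding $fv$ to $X_2$, where $v$ is a vector field, changes $[X_1,X_2]$ by $v$ along $\Gamma$. Since $n\geq5$, a generic small $v$ gives (a), which is an open condition.

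To obtain (b), approximate the frame in the $C^\infty$ topology by one that is real analytic near $\Gamma$. The brackets of length at most $K=2r+1$ are linear combinations of $\nu(m,K)$ of them. These form an analytic matrix along $\Gamma$. Outside a finite set of values of $s$, their annihilator has constant dimension, and this dimension is at least $2$. It extends across the finite set as an analytic subbundle, as one sees by dividing its Pl\"ucker coordinates by their common zeros. By continuity the extension still annihilates the brackets. A vector bundle of rank at least $2$ over an interval or a circle has a nowhere zero smooth section, and this is the required $\lambda$.

Proposition \ref{prop:cylinder} now gives a $C^r$-small perturbation with an embedded normal geodesic of the required kind. By Lemma \ref{lemma:nondeg}, a further $C^\infty$-small perturbation makes this geodesic nondegenerate. By Lemma \ref{lemma:bracket}, a last $C^\infty$-small perturbation makes the distribution bracket generating again. The geodesic survives this last step because it is nondegenerate.
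\end{proof}

\begin{cor}\label{cor:multiple}
Let $m$, $r$ and $M$ be as in Theorem \ref{thm:generic}. Fix $k\in\mathbb N$, a nonempty open set $U$ and points $x\neq y$. A $C^r$-open and dense set of structures in $\mathcal S_m(M)$ has at least $k$ closed geodesics in $U$ and at least $k$ geodesics from $x$ to $y$, all with distinct images.
\end{cor}
\begin{proof}
Take $k$ distinct constant loops in $U$. Take also $k$ paths from $x$ to $y$, each of which passes through a point missed by the others. Apply Theorem \ref{thm:generic} to these $2k$ curves with a small $\eta$, and intersect the resulting open dense sets.
\end{proof}

\begin{remark}[On noncontractible loops]
Contractibility was used only to trivialize $TM$ and $\Delta$ along $\Gamma$. Among the structures for which $TM$ and $\Delta$ are orientable, the theorem therefore holds for all loops.
\end{remark}

\begin{remark}[On structures of class $C^r$]
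The Hamiltonians of constant rank $m$ and class $C^r$ form a Baire space. The smooth ones are dense in it, and the proof of Theorem \ref{thm:generic} applies to them whether or not they are bracket generating, once Lemma \ref{lemma:bracket} is omitted. Using countably many loops, we conclude that for a residual set of such Hamiltonians the closed normal geodesics are uniformly dense among all contractible loops. At this regularity the brackets of high order are no longer defined, which is why the theorem is stated for one curve at a time.
\end{remark}

\section{The Carnot case}\label{sec:carnot}
Throughout this section $\G=\G_{m,k}$, with $m\geq2$ and $k\geq27$. Horizontal lifts of straight lines in $\R^m$ are geodesics. We show that a geodesic can leave one such line and merge into another.

\subsection{A minimizing turn}
For $\kappa\neq0$, let $f:\R\to\R$ be the $C^2$ function that vanishes for $x\leq0$ and satisfies
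\[
f''(x)=\kappa\,x^5(1-x)^5\quad\text{on }[0,1],\qquad f''=0\quad\text{elsewhere.}
\]
On $[0,1]$ it agrees with a polynomial $f_0$ of degree $12$. Its graph joins two half-lines. By the choice of $\kappa$, the angle between their directions can be any nonzero number in $(-\pi/2,\pi/2)$.

\begin{lemma}\label{lemma:turn}
For every $x_0\in\R$ there are $\varepsilon>0$ and a polynomial $P(x,y)$ of degree at most $13$ with the following property. Let $\sigma$ be the arc of the graph of $f$ over $[x_0-\varepsilon,x_0+\varepsilon]$. Then $P$ vanishes on $\sigma$, and no plane curve $\omega$ with the same endpoints and with $\int_\omega P^2dx=0$ is shorter than $\sigma$.
\end{lemma}
\begin{proof}
If $x_0\notin[0,1]$, then $\sigma$ is a segment for small $\varepsilon$. If $0<x_0<1$, take $P=y-f_0(x)$. If $x_0\in\{0,1\}$, take
\[
P=(y-l(x))(y-f_0(x)),
\]
where $l$ is the adjacent affine piece of $f$.

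Let $\omega(t)=(x(t),y(t))$, for $t\in[0,\ell]$, be a competitor parametrized by arc length, with $\ell\leq L(\sigma)$. It stays in a disc of radius $O(\varepsilon)$. The constants $c,C>0$ below do not depend on $\omega$ or on the small number $\varepsilon$. Let $T(x)=(T_1,T_2)$ be the unit tangent of the graph, and let $\alpha(t)$ be the angle between $\dot\omega(t)$ and $T(x(t))$. Put $w=y-f(x)$ and
\[
E=\int_0^\ell(1-\cos\alpha)\,dt,\qquad Q=\int_0^\ell|f''(x)|\,|w|\,dt,\qquad J=\int_0^\ell P^2\,dt .
\]

We have $T_1dx+T_2dy=\sqrt{1+f'^2}\,dx+T_2\,dw$, and $w$ vanishes at both endpoints. Integrating along $\omega$ gives
\[
\int_0^\ell\cos\alpha\,dt=L(\sigma)-\int_\omega T_2'(x)\,w\,dx.
\]
Since $|T_2'|\leq|f''|$, we obtain
\be\label{eq:gain}
\big(L(\sigma)-\ell\big)+E\leq Q.
\ee

When $|\alpha|$ is smaller than a fixed constant, we have $\dot x\geq c$. The remaining times form a set of measure at most $CE$. This has two consequences. First, the total backward displacement of $x$ is at most $CE$. Second, the constraint $\int P^2\dot x\,dt=0$ gives $J\leq CE\max P^2$. Now $P$ is Lipschitz along $\omega$ and vanishes at its endpoints, so $\max|P|^3\leq CJ$. Combining the last two inequalities,
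\be\label{eq:cost}
J^{1/3}\leq CE .
\ee

We claim that
\be\label{eq:claim}
Q\leq CJ^{12/35}.
\ee
This implies the lemma. Indeed \eqref{eq:gain}, \eqref{eq:cost} and \eqref{eq:claim} give $J^{1/3}\leq CJ^{12/35}$. Since $12/35>1/3$ and $J\leq C\varepsilon$, we must have $J=0$ when $\varepsilon$ is small. Then $Q=0$, and $\ell=L(\sigma)$ by \eqref{eq:gain}.

If $0<x_0<1$, then $w=P$ and $Q\leq CJ^{1/2}$, which gives the claim. The cases $x_0=0$ and $x_0=1$ are exchanged by $x\mapsto1-x$, so we treat the first one. Only the times with $x>0$ contribute to $Q$. Put $g=f_0-l$. At those times
\[
P=w(w+g),\qquad cx^7\leq|g|\leq Cx^7,\qquad |f''|\leq Cx^5 .
\]
Let $x_1$ be the maximum of $x(t)$ over the times at which $x\geq0$ and $|w|\geq|g|/2$. We bound $x^5|w|$ in three regions.
\begin{itemize}
\item If $|w|\leq|g|/2$, then $|P|\geq cx^7|w|$ and $|w|\leq Cx^7$. Hence $x^5|w|\leq C|P|^{6/7}$.
\item If $|w|\geq2|g|$, then $|P|\geq w^2/2$ and $x^5\leq C|w|^{5/7}$. Again $x^5|w|\leq C|P|^{6/7}$.
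\item In the remaining region $x\leq x_1$, so $x^5|w|\leq Cx_1^{12}$.
\end{itemize}
By H\"older's inequality,
\be\label{eq:Q}
Q\leq C\big(J^{3/7}+x_1^{12}\big).
\ee

Suppose $x_1>0$, and follow $\omega$ forward from a time at which this maximum is attained. At the final time $w=0$ and $g\neq0$. So there is a first time at which either $x=x_1/2$ or $|w|=|g|/2$. In the first case $x$ has moved backward by $x_1/2$, and hence $x_1\leq CE$. In the second case we are at a point with $x_1/2\leq x\leq x_1$ and $|P|\geq g^2/4\geq cx_1^{14}$. Within distance $x_1^7$ of this point we have $|\nabla P|\leq Cx_1^7$. Thus $|P|\geq cx_1^{14}$ during a time at least $cx_1^7$, and $J\geq cx_1^{35}$.

In all cases $x_1^{12}\leq C(J^{12/35}+E^{12})$. We know that $E\leq Q$ and $E\leq C\varepsilon$, so $E^{12}\leq C\varepsilon^{11}Q$. This term can be absorbed into the left side of \eqref{eq:Q}, and \eqref{eq:claim} follows.
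\end{proof}

We call \emph{turn} a copy of the graph of $f$ over $[-1,2]$, placed in an affine $2$-plane of $\R^m$ by a similarity. A turn begins and ends with a segment.

\begin{prop}\label{prop:splines}
Let $\sigma$ be a $C^1$ curve in $\R^m$, of constant speed, made of finitely many segments and turns. Then the horizontal lifts of $\sigma$ to $\G$ are geodesics.
\end{prop}
\begin{proof}
A sufficiently short arc of $\sigma$ is either a segment or, up to a similarity, an arc as in Lemma \ref{lemma:turn}. Segments lift to minimizers. In the second case, take a horizontal curve in $\G$ with the same endpoints as the lifted arc. Project it to $\R^m$, and then orthogonally to the plane of the turn. The resulting curve $\omega$ has no greater length, and it has the same endpoints as the arc. The form $P^2dx$ has coefficients of degree at most $26<k$. By (F1), its integral along $\omega$ equals its integral along the arc, which is zero. Lemma \ref{lemma:turn} shows that the competitor is not shorter.
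\end{proof}

\subsection{Density of geodesics}

\begin{thm}\label{thm:carnot}
Every nonconstant horizontal curve $\gamma:I\to\G$ of constant speed is a $W^{1,2}$-limit of geodesics with the same endpoints. If $\gamma$ is a loop, the geodesics can be taken closed.
\end{thm}
\begin{proof}
By left invariance we may assume that $\gamma(0)=e$. Put $y=\gamma(1)$. Approximate the control of $\gamma$ in $L^2$ by a piecewise constant control without zeros. Its trajectory is the lift of a polygon, and it ends near $y$. By (F3), we can append a short polygon so that the lift ends exactly at $y$.

Choose a small $t^*\in\R^N$, with nonzero coordinates, at which the map $\Phi$ of (F3) is a submersion. For $t$ near $t^*$, append the polygon with sides $t_1e_{i_1},\ldots,t_Ne_{i_N}$, followed by the reverse of the corresponding polygon for $t^*$. We obtain a family of polygons whose sides have directions independent of $t$. Their lifts end at
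\[
\Theta(t)=y\,\Phi(t)\,\Phi(t^*)^{-1}.
\]
The map $\Theta$ is a submersion at $t^*$, and $\Theta(t^*)=y$.

Any change of direction in $\R^m$ can be performed by at most three consecutive turns. At each vertex, insert such a sequence of turns, scaled by a factor $\theta>0$, and translate the rest of the curve accordingly. If $\gamma$ is a loop, insert also a final sequence that leads from the last direction to the first one. By Proposition \ref{prop:splines}, the lifts of the resulting curves are geodesics when parametrized with constant speed.

Their endpoints $\Theta_\theta(t)$ are continuous in $t$, and converge uniformly to $\Theta(t)$ as $\theta\to0$. Composing with a local right inverse of $\Theta$ and applying Brouwer's theorem, we find for small $\theta$ parameters $t_\theta\to t^*$ with $\Theta_\theta(t_\theta)=y$. If $\gamma$ is a loop, the corresponding geodesic returns to $e$, and it begins and ends with segments of the same direction. Its periodic extension is therefore a geodesic.

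The total length of the appended and inserted pieces can be made arbitrarily small. We thus obtain geodesics whose projections to $\R^m$ converge uniformly to the projection of $\gamma$, and whose lengths converge to the length of $\gamma$. All these curves have constant speed. So their controls converge weakly in $L^2$ and their norms converge, which gives strong convergence.
\end{proof}

\begin{remark}[On the nature of these geodesics]
The closed geodesics of Theorem \ref{thm:carnot} are not normal, by \cite{LP}. The polynomial that certifies their minimality changes from one turn to the next. This is possible because a straight line in $\G$ is singular with respect to many different covectors. The geodesics of Theorem \ref{thm:generic}, by contrast, are orbits of the Hamiltonian flow.
\end{remark}

\section{Appendix}
We prove here the two perturbation results used in the proof of Theorem \ref{thm:generic}.

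\begin{lemma}\label{lemma:nondeg}
Let $\gamma$ be an embedded normal geodesic, either closed or with fixed endpoints, for a frame of rank $m\geq2$. There are arbitrarily $C^\infty$-small perturbations of the frame, supported near an interior point of $\gamma$, that preserve the Hamiltonian orbit and make it nondegenerate.
\end{lemma}
\begin{proof}
Parametrize $\gamma$ by arc length. Near an interior point $\gamma(t_0)$, choose coordinates $(t,z)\in\R\times\R^{n-1}$ in which $\gamma(t)=(t,0)$ and the momentum along $\gamma$ is $dt$. Let $\zeta$ be the variable dual to $z$. Rotate the frame so that $h_1=1$ and $h_2=\cdots=h_m=0$ along the orbit.

On the level $H=\frac12$ we use $t$ as the time. The linearized flow is then generated by a time-dependent quadratic Hamiltonian in $(z,\zeta)$. If $H$ is changed by a term that vanishes to second order along the orbit, the orbit is preserved, and the quadratic part of that term is added to this Hamiltonian.

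Let $\phi$ be a bump function supported near $t_0$. We use two kinds of perturbation, cut off for $z$ away from $0$.
\begin{itemize}
\item[(i)] Add $\frac12\phi(t)B(z,z)\,\partial_t$ to $X_1$, where $B$ is a symmetric bilinear form. The added quadratic Hamiltonian is $\frac12\phi\,B(z,z)$.
\item[(ii)] Add $\phi(t)\,v\cdot\partial_z$ to $X_2$, where $v\in\R^{n-1}$. The added quadratic Hamiltonian is $\frac12\phi^2(v\cdot\zeta)^2+\phi\,(v\cdot\zeta)\,l_t(z,\zeta)$, where $l_t$ is the linear part of $h_2$.
\end{itemize}
Shrink the support of $\phi$ to $t_0$, keeping $\int\phi=1$ in (i) and $\int\phi^2=1$ in (ii). In the second case $\int|\phi|\to0$. In the limit, the perturbation inserts at time $t_0$ the time-one map of $\frac12B(z,z)$, respectively of $\frac12(v\cdot\zeta)^2$. With several consecutive bumps we can insert, up to an arbitrarily small error, any product $R$ of such maps.

These products are Zariski dense in $\mathrm{Sp}(2n-2,\R)$. Indeed, their Zariski closure is a group. It contains all the upper and lower block unipotent symplectic matrices, and these generate the symplectic group.

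Nondegeneracy after the insertion of $R$ amounts to the nonvanishing of a determinant, which is a nontrivial polynomial in $R$. In the closed case it is $\det(RR_0-\mathrm{Id})$, where $R_0$ is the linearized Poincar\'e map at $t_0$. In the other case it expresses the transversality of $R(L_0)$ and $L_1$, where $L_0$ and $L_1$ are the vertical Lagrangian subspaces at the two endpoints, transported to time $t_0$. Hence some finite sum of perturbations (i) and (ii), possibly large, makes the determinant nonzero.

Multiply this sum by a real parameter $\theta$. The coefficients of the linearized equation are polynomial in $\theta$, so the determinant is an analytic function of $\theta$. It does not vanish at $\theta=1$. Hence it does not vanish for all sufficiently small $\theta\neq0$.
\end{proof}

\begin{lemma}\label{lemma:bracket}
Let $X_1,\ldots,X_m$, with $m\geq2$, be a smooth frame on an open set $N$, bracket generating outside a compact subset of $N$. It becomes bracket generating on all of $N$ after an arbitrarily $C^\infty$-small perturbation with compact support.
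\end{lemma}
\begin{proof}
The argument goes back to Lobry \cite{Lobry}. In coordinates where $X_1=\partial_1$, the brackets $(\mathrm{ad}X_1)^jX_2$, for $0\leq j\leq2n$, are the derivatives $\partial_1^jX_2$. The jets for which these $2n+1$ vectors fail to span thus have codimension $n+2$. By Thom's transversality theorem, the frame can be $C^\infty$-approximated by one that is bracket generating everywhere. Glue this frame to the original one with a fixed, compactly supported cutoff that equals $1$ near the given compact set. In the transition region the result is still bracket generating, because this condition is $C^\infty$-open on compact sets.
\end{proof}

\end{document}
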